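# Analytic spacetime crystals near three dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the spherically symmetric massless Einstein–Klein–Gordon model has real analytic, discretely self-similar solutions with regular center and regular self-similar horizon in every dimension $D=3+\epsilon$ sufficiently close to three. The proof uses no computer. It yields families of such spacetime crystals with echoing period $\Delta=(4\pi^2+o(1))/\ln(1/\epsilon)$. The number of distinct crystals diverges as $D\to3^+$, so regularity does not determine a unique crystal. We do not determine which crystal governs the black hole threshold.

## 1 Introduction

A discretely self-similar (DSS) spacetime repeats itself, rescaled by $e^{-\Delta}$, after each step $\Delta$ in a logarithmic time $\tau$. In spherical symmetry its metric can be written as
$$
ds^2=e^{-2\tau}\Big[e^\omega\big((x^2-f^2)\,d\tau^2-2x\,d\tau\,dx+dx^2\big)+x^2d\Omega^2_{D-2}\Big]\tag{1}
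$$
with $\omega$ and $f$ periodic in $\tau$. Choptuik [1] found such a solution in the collapse of a massless scalar field $\psi$ in $D=4$. Ecker, Ecker, Grumiller and Jechtl [2] continued it numerically to real $D$ and called the solutions critical spacetime crystals. We take their boundary value problem as a definition.

A **crystal** is a solution on $0\le x\le1$ that is real analytic up to and including the regular center $x=0$ and the self-similar horizon (SSH) $x=1$. It has $f>0$ and $f(\tau,1)=1$. The shift $\tau\to\tau+\Delta/2$ preserves $\omega$ and $f$ and reverses the sign of $\psi$.

Our aim is to construct crystals rigorously as $D\to3^+$. Put
$$
\epsilon=D-3,\qquad n=1+\epsilon,\qquad L=\ln(1/\epsilon),\qquad \phi=\psi/\sqrt n .
$$
At the center, $\phi$ is a $\Delta$-periodic function of the logarithm of the proper time remaining before the singularity. If $\phi_m$ are its Fourier coefficients, then $\mathcal I=\sum_{m\in\mathbb Z}|m||\phi_m|^2$ is an invariant of the crystal.

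**Theorem.** *Fix $\vartheta>0$. For every sufficiently large $\nu_*$ there are $\epsilon_*>0$ and $C$ with the following property. If $0<\epsilon<\epsilon_*$ and $j$ is an integer with $\nu_*+\frac14\le 2\pi j/L\le\nu_*+\frac34$, there is a non-flat crystal in dimension $3+\epsilon$ whose minimal period and central amplitude obey*
$$
\Big|\Delta-\frac{4\pi^2}{L}+\frac{\ln4}{j}\Big|\le\frac{\vartheta}{j},\qquad\qquad \Big|\mathcal I-\frac{L}{2j}\Big|\le C\,\frac{\ln L}{L}.\tag{2}
$$
*On the SSH of these crystals, $\epsilon(e^\omega-1)\to0$ uniformly as $\epsilon\to0$.*

There are three consequences.

- **Existence.** Crystals exist on a whole interval $3<D<3+\epsilon_*$.
- **Non-uniqueness.** Values of $j$ that differ by a large multiple of $\ln L$ give different $\mathcal I$. Hence there are at least $cL/\ln L$ inequivalent crystals, with $c>0$.
- **Echoing period.** Letting $\nu_*$ grow slowly as $\epsilon\to0$ gives crystals with $\Delta\,\ln\frac1{D-3}\to4\pi^2$.

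The closest rigorous result is the computer-assisted existence proof of Reiterer and Trubowitz [3] for $D=4$. The eigenvalue formulation is due to Gundlach [4]. The numerics of [2] cover $3.05\le D\le5.5$. That work takes the crystal to be unique and conjectures that $\Delta$ vanishes at $D=3$ like a power of $D-3$. Its sequel [5] reaches $3.046\le D\le200$ and leaves the limit $D\to3^+$ open. The large-$D$ solutions of [6] are expansions with undetermined period, and Cicortas and Kehle [7] construct DSS exterior regions in $D=4$.

Section 2 describes the mechanism and Section 3 sets up the equations. Section 4 integrates them outward from the center. Section 5 solves the eigenvalue problem, and Section 6 concludes. Appendix A computes a reflection coefficient and Appendix B proves analyticity.

## 2 Constructing crystals near three dimensions

This Section is for orientation only and is not used in the proof.

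The geometry feels $\omega$ through $\epsilon(e^\omega-1)$. The scalar therefore propagates as in flat space until $\omega$ reaches $L$. There a thin wall forms, and outside it the spacetime is close to a Schwarzschild–Tangherlini exterior.

We trap a wave of frequency $\nu$ in this slowly shrinking cavity. The potential barrier outside the wall returns a fraction $2e^{-\pi\nu}$ of its amplitude, and the motion of the wall amplifies the returned wave by a factor $e^{Y/2}$. The wave reproduces itself if $Y\approx2\pi\nu-\ln4$ and if its round-trip phase, about $\nu L$, equals $2\pi j$. The cavity shrinks at the rate $Y/L$, so $\Delta=(Y/L)(2\pi/\nu)$, which is (2).

## 3 The model in null coordinates

### 3.1 Equations of motion

Let $r$ be the area radius, and put
$$
p=\frac{r_v}{r},\qquad q=-\frac{r_u}{r},\qquad A=\epsilon(e^\omega-1),\qquad ds^2=-4e^\omega r^2pq\,du\,dv+r^2d\Omega^2 .
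$$
With $\psi_+=\phi_v/p$ and $\psi_-=\phi_u/q$, the first-order equations of [2] become
$$
\begin{aligned}
&p_u=(1-A)pq,\qquad q_v=(A-1)pq, &&\text{(3a)}\\
&\phi_{uv}=\tfrac n2\,(q\phi_v-p\phi_u), &&\text{(3b)}\\
&\omega_v=\phi_v^2/p-Ap, &&\text{(3c)}\\
&\omega_u=Aq-\phi_u^2/q. &&\text{(3d)}
\end{aligned}
$$
We use three other forms. For the mass $\mathcal M=r^\epsilon(1-e^{-\omega})$, equations (3c) and (3d) read
$$
\mathcal M_v=(r^\epsilon-\mathcal M)\,\phi_v^2/p,\qquad \mathcal M_u=-(r^\epsilon-\mathcal M)\,\phi_u^2/q.\tag{4}
$$
In particular $\omega\ge0$ if the center is regular. For $h=r^{n/2}\phi$ and $N=e^\ell=(A+\epsilon)pq$, equation (3b) reads
$$
h_{uv}=Qh,\qquad Q=\tfrac n2\big(1-\tfrac n2-A\big)pq=\tfrac n2\big(\tfrac n2pq-N\big).\tag{5}
$$
Finally, (3) is equivalent to the semilinear system formed by (3b) and
$$
p_u=npq-N,\qquad q_v=N-npq,\qquad \ell_{uv}=(n+2)N-n(n+1)pq-n\phi_u\phi_v,\tag{6}
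$$
together with the constraints
$$
p_v=p(\ell_v+p)-\phi_v^2,\qquad q_u=q(\ell_u-q)+\phi_u^2 .\tag{7}
$$

We evolve in $\xi=v-u$, with $T=(u+v)/2$ as the periodic variable. The defects of the two constraints obey $c_u=nqc$ and $c_v=-npc$, respectively, so (7) propagates. Since $N>0$, positivity of $p$ and $q$ also propagates towards larger $\xi$.

### 3.2 Periodicity and parameters

Take $\nu\in[\nu_*,\nu_*+1]$ and $Y_1\in[-4,2]$, and put
$$
P=2\pi/\nu,\qquad Y=2\pi\nu+Y_1,\qquad\eta=Y/L .
$$
We require $T\to T+P/2$ to act as $(r,\omega,\phi)\to(e^{-\eta P/2}r,\omega,-\phi)$. Thus $\Delta=\eta P$.

Let $\langle\cdot\rangle$ be the average over a period. Let $\mathcal W$ be the Banach algebra of functions $F=\sum F_me^{im\nu T}$ with norm $\|F\|=\sum(1+|m|)^{1/4}|F_m|$. We regard them as functions of the angle $\nu T$. Translations are isometries of $\mathcal W$, and
$$\|F\|\le C\|F\|_{L^2}^{1/8}\|F\|_{H^1}^{7/8}.$$
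In particular $H^1$ embeds compactly in $\mathcal W$.

The incoming waveform is
$$
g=\frac{\sqrt2\cos\nu T+g_\perp}{\sqrt{1+\langle g_\perp^2\rangle}},\qquad\|g_\perp\|\le1,\tag{8}
$$
where $g_\perp$ is real and contains only odd modes with $|m|\ge3$. Its Hilbert transform $\tilde g$ has coefficients $\tilde g_m=i\,\mathrm{sgn}(m)\,g_m$. Both have mean square $1$.

Let $\mathcal K$ be the convex set of all triples $(g_\perp,\nu,Y_1)$. Constants may depend on $\nu_*$ unless they are called absolute. Except in Lemma 4, $o(1)$ refers to $L\to\infty$, uniformly on $\mathcal K$.

## 4 From the center to the horizon

In this Section we build a solution for each point of $\mathcal K$ and measure the radiation that it needs to receive from outside.

### 4.1 Cavity

Let $\Gamma$ be the curve $\xi=\xi_0:=L-L^{1/8}$.

**Lemma 1.** *For large $L$ there is a solution of (3) on $0<\xi\le\xi_0$ with the required symmetry, such that*
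$$
r=\omega=0,\quad r_v=\eta e^{-\eta u}\quad\text{at }\xi=0,\qquad\qquad h_v=\sqrt\eta\,e^{-n\eta v/2}g(v)\quad\text{on }\Gamma .
$$
*It depends continuously on the point of $\mathcal K$, and analytically on $g$ in a complex neighborhood. It has $\mathcal I=\pi/\nu+O(\eta)$. On $\Gamma$ the functions $p,q,\ell$ are $C^1$, $re^{\eta u}$ is comparable to $1$, and*
$$
\begin{gathered}
p,q=O(\eta),\qquad h_u=\sqrt\eta\,e^{-n\eta u/2}\big(\tilde g(u)+O(\eta)\big),\\
\ell_v=g(v)^2+O(\eta),\qquad \ell_u=-\tilde g(u)^2+O(\eta),\qquad\langle\ell\rangle=-L^{1/8}+O(\ln L).
\end{gathered}\tag{9}
$$

*Proof.* We iterate on $P/2$-periodic functions $A$ in the ball $\|A(\cdot,\xi)\|\le\sigma\xi^{2-n}$, where $\sigma=\exp(-\frac12L^{1/8})$. Note that $\sigma$ is smaller than any power of $1/L$.

*Step 1: the radius.* The flat solution $r_0=e^{-\eta u}-e^{-\eta v}$ has $p_0=\eta/(e^{\eta\xi}-1)$ and $q_0=\eta/(1-e^{-\eta\xi})$. Both are comparable to $1/\xi$ and equal $1/\xi+O(\eta)$. Their product is $\xi^{-2}+O(\eta^2)$.

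Write $r_v=r_{0v}e^\alpha$ and $r_u=r_{0u}e^\beta$. Then (3a) and the conditions at the center become
$$
\alpha=\int_u^v(Aq)(u',v)\,du',\qquad\beta=\int_u^v(Ap)(u,v')\,dv',\qquad r=\int_u^vr_{0v}e^\alpha\,dv' .
$$
For given $A$ this is a contraction. It yields $\alpha,\ \beta,\ r/r_0-1=O(\sigma\xi^{2-n})$ in $\mathcal W$. Hence
$$Q=\frac{n(2-n)}{4\xi^2}+Q_1,\qquad \|Q_1\|\le C(\eta^2+\sigma\xi^{-n}).$$

*Step 2: the scalar field.* Put $h=\sqrt\eta\,e^{-n\eta T/2}H$ and $\mu=\frac12(m\nu+in\eta/2)$. Only odd $m$ occur. We treat $m>0$, the other modes being conjugate. Equation (5) becomes
$$
H_m''+\Big(\mu^2+\frac{n(2-n)}{4\xi^2}\Big)H_m=-S_m,\qquad S=Q_1H .
$$
The regular homogeneous solution is $B(\mu\xi)$, where
$$B(z)=\sqrt{2\pi z}\,J_{\epsilon/2}(z)=2\cos(z-n\pi/4)+O(1/z).$$
The expansion may be differentiated, and it applies because $|\mathrm{Im}\,\mu|\,\xi\le Y$.

Write $H_m$ as $c_mB(\mu\xi)$ plus the solution of the Volterra equation from the center. The quantity $e_m=|H_m'-nH_m/(2\xi)|+|\mu H_m|$ obeys
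$$
e_m(\xi)\le C|\mu c_m|\min\big(1,|\mu\xi|^{1/2}\big)+C\int_0^\xi|S_m|.\tag{10}
$$
For $|\mu|\xi\le1$ this follows from Gronwall's inequality, since $k=\xi^{-n/2}H_m$ solves $(\xi^nk')'=-\mu^2\xi^nk-\xi^{n/2}S_m$. For $|\mu|\xi\ge1$ we vary the constants in $e^{\pm i\mu\xi}$ and use $\int d\xi/(|\mu|\xi^2)\le1$.

The condition on $\Gamma$ is $i\mu H_m+H_m'=g_me^{i\mu\xi_0}$. It fixes
$$
2i\mu c_m=e^{in\pi/4}g_m\big(1+O(\eta)\big)+O\Big(\int_0^{\xi_0}|S_m|\Big).
$$
Let $\|H\|_*=\sup_\xi\sum(1+|m|)^{1/4}e_m$. Integrating $(\xi^{-n/2}H)'$ gives $\|H(\xi)\|\le C\min(1,\xi^{n/2})\|H\|_*$. Therefore $\int\|S\|\,d\xi\le C\eta\|H\|_*$. A Neumann series now gives a unique $H$, within $O(\eta)$ in $\|\cdot\|_*$ of the solution with $S=0$.

The cosine form of $B$ gives the formula for $h_u$ in (9). From $r^{n/2}\phi_v=h_v-\frac n2ph$ and its counterpart for $\phi_u$ we obtain, in $\mathcal W$,
$$
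\begin{aligned}
&\phi_v^2/p,\ \phi_u^2/q=O(\xi^{-\epsilon})&&(\xi\le1),\\
&\phi_v^2/p=g(v)^2+O(1/\xi),\qquad\phi_u^2/q=\tilde g(u)^2+O(1/\xi)&&(\xi\ge1).
\end{aligned}\tag{11}
$$

*Step 3: the Weyl factor.* Integrate (3c) from the center. Since $\langle g^2\rangle=1$, we find $\|\omega\|\le C\xi^{2-n}$ for $\xi\le1$ and $\|\omega-\xi\|\le C\ln L$ for $\xi\ge1$. The new function $\epsilon(e^\omega-1)$ therefore has norm at most $L^Ce^{-L^{1/8}}\xi^{2-n}$ and lies in the ball.

Repeating Steps 1 and 2 for differences bounds the change in $\omega$ by $L^C$ times the change in $A$, both with weight $\xi^{2-n}$. So the iteration has Lipschitz constant $L^Ce^{-L^{1/8}}$. Its fixed point solves (3a)–(3c). Every step is analytic in $(A,g)$ and continuous in $(\nu,Y_1)$.

*Step 4: the remaining equation.* In the supremum norm, (10) improves the first line of (11) to $O(\xi^{1/2-\epsilon})$. Thus
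$$\partial_u(\phi_v^2/p)=-n\phi_u\phi_v+(A+\epsilon)q\phi_v^2/p$$
is integrable at the center. By the first equation in (4), $\mathcal M_u$ exists and vanishes there. The defect of the second equation in (4) then vanishes at the center and obeys $c_v=-(\phi_v^2/p)c$. This proves (3d).

Likewise $\partial_v(Aq)=(A+\epsilon)q\phi_v^2/p-nApq$ and its counterpart $\partial_u(Ap)$ are integrable. They give $\alpha_v,\beta_u=O(\sigma L^C)$, so that $\partial_v\ln p$ and $\partial_u\ln q$ are $O(\eta)$ on $\Gamma$. The rest of (9) follows from $\ell=\omega-L+\ln(pq)$ and (11).

*Step 5: the central amplitude.* The remaining proper time at the center is $2e^{-\eta T}$. The behavior of $B$ at zero gives $|\phi_m|^2=2\pi|\mu|^n|c_m|^2(1+O(\epsilon\ln L))$. Summing over $m$ gives $\mathcal I=\pi\langle g^2\rangle/\nu+O(\eta)$. ∎

### 4.2 Wall and barrier

Outside the cavity we compare with a static vacuum solution. Its time coordinates $U(u)$ and $V(v)$ depend on the waveform:
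$$
\frac1{V'}=\int_{-\infty}^v\exp\Big(-\int_{v'}^vg^2\Big)dv',\qquad\frac1{U'}=\int_u^\infty\exp\Big(-\int_u^{u'}\tilde g^2\Big)du'.\tag{12}
$$
Then $V''=V'(g^2-V')$ and $U''=U'(U'-\tilde g^2)$. Both $U'$ and $V'$ have mean $1$ and equal $1+O(1/\nu)$. We normalize $U-u$ and $V-v$ to have mean zero. As functions of the angle, $\nu(U-u)$ and $\nu(V-v)$ are $O(1/\nu)$ in $C^2$, with absolute constants.

Define $s(\rho)>0$ by $\rho=\mathrm{Ei}(s)$. Then $s'=se^{-s}$, and $s\sim e^{\rho-\gamma_E}$ as $\rho\to-\infty$, where $\gamma_E$ is Euler's constant. Put
$$
\xi_w=\xi_0-\gamma_E+\langle\ln U'V'\rangle-\langle\ell\rangle|_\Gamma=L+O(\ln L),\qquad y=\xi-\xi_w,\qquad\rho=V-U-\xi_w .
$$
Note that $|\rho-y|\le1$. The functions
$$
\bar p=se^{-s}V',\qquad\bar q=se^{-s}U',\qquad\bar N=e^{\bar\ell}=se^{-2s}U'V'\tag{13}
$$
solve (6) with $n=1$ and $\phi=0$. Their potential is
$$\bar Q=W(\rho)U'V',\qquad W=\tfrac14s(s-2)e^{-2s}.$$
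The function $W$ decays exponentially as $\rho\to-\infty$ and like $1/(4\rho^2)$ as $\rho\to+\infty$.

Let $Z=\eta^{-1/2}e^{n\eta u/2}h$. Let $\bar Z$ be the antiperiodic solution of $\bar Z_{uv}=\bar Q\bar Z$ with $\bar Z_u\to\tilde g(u)$ and $\bar Z_v\to e^{-Y/2}g(v)$ as $\rho\to-\infty$. An antiperiodic function vanishes once in each half period, so it is bounded by its first derivatives. Since $W$ is integrable, $\bar Z$ exists and is bounded in $C^1$.

**Lemma 2.** *Fix $K\ge0$. For large $L$ the solution extends from $\Gamma$ to $y=K$. In this region $\partial\phi=O(\sqrt\eta)$ and $Z-\bar Z=o(1)$ in $C^1$. Moreover $p,q,\ell,\partial\ell$ differ from their barred values by $O(L^{-3/4})$. The constants may depend on $K$.*

*Proof.* Put
$$
E(y)=\sup_T\big(|p-\bar p|+|q-\bar q|+|\ell-\bar\ell|\big)+(K+1-y)\sup_T|\partial\ell-\partial\bar\ell| .
$$
By (12), $\bar\ell_v=g^2+O(e^y)$ and $\bar\ell_u=-\tilde g^2+O(e^y)$. Hence (9) and the choice of $\xi_w$ give $E=O(\eta L^{1/8})$ on $\Gamma$.

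Assume $E\le L^{-1/2}$. The barred functions in (13) are $O(e^y)$, and the region has width $O(L^{1/8})$. So $p+q$ has bounded integral, and (3b) gives $\partial\phi=O(\sqrt\eta)$.

Integrate the difference of the two systems (6) along null rays, using $E^2\le C\eta$. This gives
$$
E(y)\le C\eta L^{1/8}+C\int^y(K+1-y')\big(\eta+e^{y'}E(y')\big)\,dy' .
$$
Gronwall's inequality yields $E\le C\eta L^{1/4}$, which closes the bootstrap.

It follows that $\int\sup_T|Q-\bar Q|\,d\xi=o(1)$. We have $Z_{uv}=QZ+\frac12n\eta Z_v$, and the data for $Z$ and $\bar Z$ on $\Gamma$ differ by $O(\eta L^{1/8})$. A second use of Gronwall's inequality finishes the proof. ∎

### 4.3 Far zone and return map

Fix an absolute $K_0$ so large that $1/s\le1/40$ and $\bar p,\bar q\le1/20$ for $y\ge K_0$. Put $\xi_1=\xi_w+K_0$. On $\xi=\xi_1$, Lemma 2 gives $A=1/s+o(1)\le1/32$, $p,q\le1/10$ and $\phi_v^2/p=O(\eta)$.

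Let $\mathcal A(\xi)$ be the supremum of $\max(A,\phi_v^2/p)$ between $\xi_1$ and $\xi$. The *far zone* is the set of $\xi\ge\xi_1$ with $\mathcal A\le1/8$. There $p$ and $q$ stay bounded by (3a), and so does $N$. The semilinear system therefore cannot break down in this zone.

Let $\chi_0$ be continuous and non-increasing, equal to $1$ up to $1/16$ and to $0$ from $1/8$ on. Put $\chi=\chi_0(\mathcal A)$ in the far zone, $\chi=1$ before it, and $\chi=0$ after it. Define the return map
$$
\mathcal R(v)=\eta^{-1/2}e^{n\eta v/2}\int_{-\infty}^{v-\xi_0}\chi\,Qh\,du,\qquad\qquad\bar{\mathcal R}(v)=e^{Y/2}\int_{-\infty}^\infty\bar Q\bar Z\,du.\tag{14}
$$
If $\chi\equiv1$, then by (5) the equation $\mathcal R=g$ says that $h_v\to0$ as $u\to-\infty$. In other words, no radiation comes in from outside.

**Lemma 3.** *In the far zone, $|h|+|h_u|+|h_v|\le C\sqrt\eta\,e^{-n\eta u/2}$ and*
$$
\int_{-\infty}^u\chi|Qh|(u',v)\,du'\le C\sqrt\eta\,e^{-n\eta u/2}\,p(u,v).\tag{15}
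$$
*The map $\mathcal R:\mathcal K\to\mathcal W$ is continuous with relatively compact image, and $\|\mathcal R-\bar{\mathcal R}\|=o(1)$.*

*Proof.* Let $E$ be the supremum of $\eta^{-1/2}e^{n\eta u/2}(|h_u|+|h_v|)$ up to a given $\xi$. Antiperiodicity gives $|Z|\le E$. We have $|Q|\le pq$, and (3a) gives $pq\le\frac87p_u$ and $pq\le-\frac87q_v$. Integrating (5) from $\xi_1$ along both families of null rays gives $E\le C+E/2$. This proves the first bound.

Now follow an ingoing ray into the past, from $(u,v)$ to $(u',v)$, and write $r'=r(u',v)$. Then
$$
p(u',v)\le p(u,v)\,(r/r')^{7/8},\qquad e^{\eta(u-u')}\le2r'/r .
$$
The first inequality follows from (3a). The second follows from $r(u-P,v)=e^{\Delta}r(u,v+P)\ge e^\Delta r(u,v)$. Since $q\,|du'|=dr'/r'$ and $n/2<7/8$, we obtain (15).

The same inequalities show that $e^{n\eta\xi/2}p$ decays exponentially in $\xi$ at fixed $L$. So (14) converges uniformly on $\mathcal K$. Continuous dependence on finite intervals then makes $\mathcal R$ continuous into $C^0$.

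For fixed $K$ and large $L$ we have $\chi=1$ on $y\le K$. This part of $\mathcal R-\bar{\mathcal R}$ is $o(1)$ by Lemma 2. By (15), the remaining part of $\mathcal R$ is at most $C\sup_T\bar p|_{y=K}+o(1)$. This is small for large $K$, as is the tail of $\bar{\mathcal R}$. Hence $\mathcal R-\bar{\mathcal R}=o(1)$ in $C^0$.

Next we bound the Lipschitz constant of $\mathcal R$. For $\xi_0\le\xi\le\xi_1$, equations (5)–(7) give $|Q_v|\le C(N+p+q)$, which has bounded integral. In the far zone $|Q_v|\le Cpq\,(1+|\partial_v\ln p|)$, and
$$
\partial_u\partial_v\ln p=-(A+\epsilon)q\,(\phi_v^2/p-Ap)-(1-A)^2pq=O(q).
$$
Thus $\partial_v\ln p$ grows at most like $\ln r'$, which the power decay above absorbs. The cutoff and the endpoint $\xi_0$ contribute a bounded amount, because $\chi$ is monotone.

So $\mathcal R$ is bounded in $H^1$, and so is $\bar{\mathcal R}$ by (17) below. The interpolation inequality of Section 3.2 gives the remaining claims. ∎

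## 5 The echoing period

### 5.1 Reflection by the barrier

Let $\Phi_k$ solve $\Phi''+(k^2+W)\Phi=0$ with
$$
\Phi_k\sim e^{-ik\rho}\quad(\rho\to+\infty),\qquad\Phi_k\sim a(k)e^{-ik\rho}+b(k)e^{ik\rho}\quad(\rho\to-\infty).
$$

**Lemma 4.** *The coefficients are continuous for $k>0$. As $k\to\infty$,*
$$
a(k)=1+O(1/k),\qquad|b(k)|=(2+o(1))\,e^{-2\pi k}.\tag{16}
$$

The proof is in Appendix A.

In the coordinates $U,V$ the equation for $\bar Z$ separates, and mode $m$ has $k=m\nu/2$. Suppose a mode equals $Fe^{-ik\rho}+Ge^{ik\rho}$ at $\rho=-\infty$. Its Wronskian with $\Phi_k$ shows that its incoming amplitude at $\rho=+\infty$ is $aG-bF$.

By (14), $e^{-Y/2}\bar{\mathcal R}$ is the difference between the values of $\bar Z_v$ at $\rho=-\infty$ and $\rho=+\infty$. Therefore
$$
\bar{\mathcal R}=V'\sum_{m\text{ odd}}\Big[(1-a_m)\,\langle ge^{-im\nu V}\rangle+e^{Y/2}b_m\,e^{-im\nu\xi_w}\langle\tilde ge^{-im\nu U}\rangle\Big]e^{im\nu V}.\tag{17}
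$$
Here $a_m=a(m\nu/2)$ and $b_m=b(m\nu/2)$, with complex conjugates for $m<0$.

Recall that $\nu U$ and $\nu V$ are within $O(1/\nu)$ of the angle in $C^2$. By (16), the terms containing $1-a_m$ sum to $O(1/\nu)$ in $H^1$. The terms containing $b_m$ with $|m|\ge3$ are exponentially small in $\nu$. Also $\langle\tilde ge^{-i\nu U}\rangle=ig_1+O(1/\nu)$. With Lemma 3 we conclude that, in $\mathcal W$,
$$
\mathcal R=\big(\lambda_0\,g_1e^{i\nu v}+\text{c.c.}\big)+O(1/\nu_*)+o(1),\qquad\lambda_0=i\,e^{Y/2}\,b(\nu/2)\,e^{-i\nu\xi_w}.\tag{18}
$$
The constant in $O(1/\nu_*)$ is absolute.

### 5.2 Fixed point

Put $\lambda=\mathcal R_1/g_1$, noting that $g_1\ge1/2$. By (16), $|\lambda_0|/(2e^{Y_1/2})\to1$ as $\nu_*\to\infty$. Choose first $\nu_*$ and then $L$ large. Then (18) gives the following on $\mathcal K$.

1. The part $\mathcal R_\perp$ of $\mathcal R$ with $|m|\ge3$ has norm at most $1/2$.
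2. We have $|\lambda|<1$ at $Y_1=-4$ and $|\lambda|>1$ at $Y_1=2$.
3. We have $|\lambda/\lambda_0-1|<1/2$. Hence $\lambda=|\lambda|e^{-i\Theta}$ with a continuous function $\Theta=\nu\xi_w+O(1)=\nu L+O(\ln L)$.

For $j$ as in the Theorem, $\Theta<2\pi j$ at $\nu=\nu_*$ and $\Theta>2\pi j$ at $\nu=\nu_*+1$. Consider the map
$$
(g_\perp,\nu,Y_1)\mapsto\Big(\sqrt{1+\langle g_\perp^2\rangle}\;\mathcal R_\perp,\ \ [\nu-\Theta+2\pi j],\ \ [Y_1-\ln|\lambda|]\Big),
$$
where square brackets denote the nearest point of the allowed interval. It is a continuous compact map of $\mathcal K$ into itself. Schauder's theorem gives a fixed point.

The signs at the endpoints force $\nu$ and $Y_1$ to be interior points. Hence $\Theta=2\pi j$ and $|\lambda|=1$, so $\lambda=1$. Together with the first component, this says
$$
\mathcal R=g,\qquad\nu L=2\pi j+O(\ln L).\tag{19}
$$
Moreover, $|\lambda|=1$ and (18) make $Y_1+\ln4$ as small as we wish when $\nu_*$ and $L$ are large.

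### 5.3 Removing the cutoff

Work at the fixed point, in the part of the far zone where $\mathcal A\le1/16$. There (5) and (19) give $h_v=\int_{-\infty}^u\chi Qh\,du'$. By Lemma 3,
$$
|\psi_+|=\Big|\frac{h_v}{p\,r^{n/2}}-\frac n2\phi\Big|\le C\sqrt\eta\,(re^{\eta u})^{-n/2}.
$$
The quantity $re^{\eta u}$ increases along outgoing rays, with logarithmic derivative $p$, and is comparable to $1$ on $\Gamma$. Therefore $\phi_v^2/p=p\psi_+^2=O(\eta)$ and $\int p\psi_+^2\,dv=O(\eta)$.

Since $A\ge0$, equation (3c) shows that $A+\epsilon$ grows by at most a factor $e^{C\eta}$ along outgoing rays. So $\mathcal A\le1/20$. By continuity, $\chi\equiv1$ and the solution exists for all $\xi$.

Since $p$ decays exponentially, $r,\phi,\omega$ and $q>0$ have limits as $v\to\infty$. Appendix B shows that this limit is a regular SSH and that the solution is a crystal.

### 5.4 Proof of the Theorem

We have $\Delta=\eta P=4\pi^2/L+2\pi Y_1/(\nu L)$. By (19) and the estimate on $Y_1$, this gives the first bound in (2). The second follows from Lemma 1 and (19).

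The coefficient $\phi_1$ is nonzero. So the crystal is not flat, and $\Delta$ is its minimal period.

Finally, apply the growth bound of Section 5.3 starting from $y=K$. It gives $A\le1/s(K-1)+o(1)$ on the SSH for every fixed large $K$. Hence $A\to0$ there. ∎

## 6 Conclusions

### 6.1 Summary

For all $D$ sufficiently close to three we have constructed many analytic solutions of the boundary value problem of [2]. Their periods are given by (2). The constant $4\pi^2$ comes from the position of the singularity $r=0$ in the complex tortoise coordinate, at distance $\pi$ from the real axis.

### 6.2 Status of earlier conjectures

- The uniqueness of crystals assumed in [2] fails near $D=3$.
- Along our families $\Delta\to0$, as the weak form of the fourth conjecture of [2] predicts. The decay is logarithmic, so the power-law form of that conjecture is false as a statement about all crystals.
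- On the SSH, $\langle\psi_-^2\rangle=\langle A\rangle$. The exponent of the singular branch in [2] is $\delta=(2\langle\psi_-^2\rangle+D-4)/(2-2\langle\psi_-^2\rangle)$. For our families it tends to $-\frac12$, the value suggested there.

### 6.3 Outlook

We have not shown that any of our crystals lies on the branch continued from $D=4$. We expect them to be excited states with many unstable modes, and we make no claim about the Choptuik exponent. The value of $\epsilon_*$ given by the proof is extremely small, so there is no overlap with existing numerical data.

The vector $\partial_u+\partial_v$ generates the echoes and is timelike everywhere inside the SSH. We do not assert the same for $\partial_\tau$ in the chart (1), that is, the inequality $x\le f$ used in [2]. A numerical search for these crystals is therefore best done in null coordinates, as in [3, 5].

## Appendix A Reflection coefficient

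We prove Lemma 4. Using Bessel functions near $r=0$ is the idea of Motl and Neitzke [8]. The analogous real-frequency result for Schwarzschild black holes appears in [9].

Continuity and the estimate for $a$ follow from the Volterra equation for $\Phi_k$, since $W\in L^1$.

To estimate $b$, consider $\rho=\mathrm{Ei}(s)$ on the strip $0<\mathrm{Im}\,s<\pi$. Its boundary is mapped as follows.

- The positive axis maps onto the real line.
- The negative axis maps onto the half-line $\mathrm{Im}\,\rho=\pi$, $\mathrm{Re}\,\rho<0$.
- The line $\mathrm{Im}\,s=\pi$ maps into $\mathrm{Im}\,\rho>\pi$. Indeed $\mathrm{Im}\,\rho$ starts from $\pi$ and has derivative $\pi e^{\mathrm{Re}\,s}/|s|^2>0$.

At both ends of the strip, $\mathrm{Ei}(s)-i\pi=(e^s/s)(1+O(1/s))$. By the argument principle, each $\rho$ with $0<\mathrm{Im}\,\rho<\pi$ has exactly one preimage. So $W$ extends holomorphically to that strip.

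As a function of $s$, the product $(\rho-i\pi)^2W$ is continuous on the closed strip and tends to $\frac14$ at both ends. It is therefore bounded. For $s=s_1+is_2$ with $s_2>0$, the quantity
$$e^{-is_2}\big(\mathrm{Ei}(s)-i\pi\big)=\int_{-\infty}^{s_1}\frac{e^t\,dt}{t+is_2}$$
has negative imaginary part. Thus $\rho\to i\pi$ forces $\mathrm{Re}\,s\to-\infty$, and then $(\rho-i\pi)^2W\to\frac14$.

The bound on $W$ lets us continue the solution $\overline{\Phi_k}\sim e^{ik\rho}$ to each horizontal line in the strip, with unchanged asymptotics at both ends. Take $\rho=i\pi+z/k$ with $\mathrm{Im}\,z=-1$. By dominated convergence, the rescaled potential $W/k^2$ tends to $1/(4z^2)$ in $L^1$ on this line.

The scattering coefficients therefore converge to those of $\sqrt z\,H_0^{(1)}(z)$. Since $H_0^{(1)}(ze^{-i\pi})=2H_0^{(1)}(z)+H_0^{(2)}(z)$, the limiting coefficient of $e^{-iz}$ has modulus $2$. Finally, $e^{\pm ik\rho}=e^{\mp\pi k}e^{\pm iz}$, which gives $|b|e^{2\pi k}\to2$. ∎

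## Appendix B Analyticity

Here $\epsilon$, $\nu$ and $\eta$ are fixed, and constants may depend on them.

### B.1 Time direction

Put $X=(\phi,\omega,q)$, $w=\psi_++\frac n2\phi$ and $\kappa_1=(1-\frac n2-A)q$. In the far zone $\kappa_1$ is bounded below by a positive constant. The function $w$ is bounded and solves $w_u=\kappa_1(\frac n2\phi-w)$. Hence, for $\xi\ge\xi_2\ge\xi_1$,
$$
\begin{aligned}
w&=\frac n2\int_{-\infty}^u\exp\Big(-\int_{u'}^u\kappa_1\Big)\kappa_1\phi\,du',\\
p&=p|_{\xi_2}\exp\Big(-\int_u^{v-\xi_2}(1-A)q\,du'\Big),\\
X&=X|_{\xi_2}+\int_{u+\xi_2}^vp\,\big(\psi_+,\ \psi_+^2-A,\ (A-1)q\big)\,dv' .
\end{aligned}\tag{20}
$$
This is an analytic fixed point equation for bounded continuous $X$. Its derivative at our solution is $O(\sup p|_{\xi_2})$, which is small for large $\xi_2$. So all nearby complex data $(X,p)|_{\xi_2}$ determine a solution analytically. Since $X_v$ is bounded, $w|_{\xi_2}$ is locally bounded in $C^1$.

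For $\hat g$ near $g$ in the complexified odd modes of $\mathcal W$, solve from the center to $\xi_2$ and then apply (20). Put
$$
\hat{\mathcal R}[\hat g]=\eta^{-1/2}e^{n\eta v/2}\Big[(p\,r^{n/2}w)\big|_{\xi_2}+\int_{v-\xi_2}^{v-\xi_0}Qh\,du\Big].
$$
This map is analytic into $\mathcal W$, locally bounded in $C^1$, and commutes with translations. All small translates $g(\cdot+t)$ are fixed points of it.

We now use a standard Lyapunov–Schmidt argument. By Cauchy's estimate, the derivative of $\hat{\mathcal R}$ maps boundedly into $C^1$. Its projection onto sufficiently high modes thus has norm less than $1/2$. Near $g$, the high modes of a fixed point are therefore an analytic function of its finitely many low modes.

The low modes of $g(\cdot+t)$ are analytic in $t$. Hence $t\mapsto g(\cdot+t)$ is analytic with values in $\mathcal W$. It follows that the solution is holomorphic in $T$ on a strip, with uniform bounds at the center and as $\xi\to\infty$. The Cauchy–Kovalevskaya theorem and uniqueness for (6) then give joint analyticity for $0<\xi<\infty$.

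### B.2 Self-similar horizon

The limit $X_\infty(u)$ at $v=\infty$ is analytic and is approached exponentially. Write $(1-A_\infty)q_\infty=\kappa+d'/d$, with a constant $\kappa>0$ and a positive periodic function $d(u)$. Put
$$
\varpi=\int_{-\infty}^u\big[(1-A)q-(1-A_\infty)q_\infty\big]\,du' .
$$
By (3a), $p=e^{\kappa u}d(u)\,e^{\varpi}c(v)$ for some positive function $c$ with $c(v+P)=e^{-\kappa P}c(v)$.

Use the coordinate $z=-e^{\kappa u}\int_v^\infty c\,dv'$. The ingoing rays are $z\propto e^{\kappa u}$, we have $\partial_z\ln r=d\,e^\varpi$, and
$$
X=X_\infty+\int_0^zd\,e^\varpi\big(\psi_+,\ \psi_+^2-A,\ (A-1)q\big)\,dz' .
$$
Use the norm $\sup|X-X_\infty|/|z|$ on $|z|\le z_0$. A change of $X$ of unit norm changes $X$, $\varpi$ and $w$ pointwise by $O(z_0)$. So for small $z_0$ this equation is a contraction on a ball containing our solution.

The estimate holds for continuous functions on $-z_0\le z\le0$. It also holds for functions holomorphic in $|z|<z_0$ and in a thin strip in $u$. By uniqueness the two fixed points agree, so $X$, $\varpi$ and $r$ are analytic at $z=0$.

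In the null coordinates $(u,ze^{-\kappa u})$ the metric is analytic and non-degenerate. The curve $z=0$ is an ingoing null ray invariant under the echoes. It is the SSH.

### B.3 Center

We use the following theorem [10]. Consider $t\,\partial_tF+\Lambda F=t\,G(t,T,F,F_T)$, with $G$ analytic and $t^\Lambda$ bounded for $0<t<1$. There is a unique solution near $t=0$ that is analytic in $T$, continuous in $t$, and tends to zero as $t\to0$. It is analytic for $t>0$ and depends analytically on parameters.

This solution is also analytic at $t=0$. To see this, replace $t$ by $\zeta t$, treat $\zeta$ as a parameter, and evaluate at a fixed small $t>0$.

By Lemma 1 and Appendix B.1, $\phi$ and its $T$-derivatives are continuous at the center. Integrating $(r^n\phi_\xi)_\xi=\frac14(r^n\phi_T)_T$ gives $\phi_\xi=O(\xi)$. Then $\omega$, $\alpha$, $\beta$ and $r/r_0-1$ are $O(\xi^2)$. So the vector
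$$
F=\Big(\phi_T-\phi_T|_{\xi=0},\ \ \phi_\xi,\ \ \frac\omega\xi,\ \ \frac\alpha\xi,\ \ \frac\beta\xi,\ \ \frac{r/r_0-1}{\xi}\Big)
$$
tends to zero. By (3) it solves a system of the stated form with $t=\xi$ and
$$
\Lambda F=\big(0,\ nF_2,\ nF_3,\ F_4-\epsilon F_3,\ F_5-\epsilon F_3,\ 2F_6-F_4\big).
$$
Hence the solution is analytic at the center. The equations are invariant under $u\leftrightarrow v$, $r\to-r$. By uniqueness, $\phi$ and $\omega$ are even in $\xi$ and $r$ is odd.

### B.4 Polar coordinates

The curves $q\,du+p\,dv=0$ are orthogonal to the curves of constant $r$. They form an analytic foliation whose leaves join the center to the SSH and meet both transversally. Label each leaf by $t=-r$ at its SSH end.

The two-dimensional metric becomes $e^\omega(-f^2dt^2+dr^2)$ with analytic $f>0$. Since $r=-t$ is null, $f=1$ there. Setting $t=-e^{-\tau}$ and $r=xe^{-\tau}$ gives (1), and $T\to T+P/2$ acts as $\tau\to\tau+\Delta/2$. The solution is therefore a crystal. ∎

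## References

1. M. W. Choptuik, Phys. Rev. Lett. **70** (1993) 9.
2. C. Ecker, F. Ecker, D. Grumiller and T. Jechtl, *Critical spacetime crystals in continuous dimensions*, SciPost Phys. **20** (2026) 176, arXiv:2602.10185.
3. M. Reiterer and E. Trubowitz, *Choptuik's critical spacetime exists*, Commun. Math. Phys. **368** (2019) 143, arXiv:1203.3766.
4. C. Gundlach, Phys. Rev. Lett. **75** (1995) 3214; J. M. Martín-García and C. Gundlach, Phys. Rev. D **68** (2003) 024011.
5. C. Ecker, F. Ecker and D. Grumiller, *Critical collapse remains discretely self-similar at large D*, arXiv:2611.07007.
6. C. Ecker, F. Ecker and D. Grumiller, Phys. Rev. Lett. **136** (2026) 191401, arXiv:2601.14358.
7. S. Cicortas and C. Kehle, *Discretely self-similar exterior-naked singularities for the Einstein-scalar field system*, arXiv:2412.09540.
8. L. Motl and A. Neitzke, arXiv:hep-th/0301173; A. Neitzke, arXiv:hep-th/0304080.
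9. *Black hole reflection amplitudes via interior analytic continuation*, arXiv:2612.35647.
10. S. Kichenassamy and A. D. Rendall, Class. Quantum Grav. **15** (1998) 1339, in the form of Theorem 4.2 and Remark 4.2 of L. Andersson and A. D. Rendall, *Quiescent cosmological singularities*, arXiv:gr-qc/0001047.
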